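\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\Ins}{\textup{\textsf{Insert}}}
\newcommand{\Del}{\textup{\textsf{Delete}}}

\title{Parallel sampling in the local lemma regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniformly random solution of a constraint satisfaction problem with bounded local parameters can be generated exactly, in polylogarithmic depth and near-linear work, when the violation probability $p$ and the dependency degree $D$ satisfy $40p(D+1)^2\le1$. The same process gives a distributed sampler with $O(\log n)$ rounds, which is optimal. Previous samplers for general constraints were sequential. The condition is within a constant factor of the bound beyond which sampling is NP-hard.
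\end{abstract}
\maketitle

\section{Introduction}

We study how quickly a uniformly random solution of a constraint satisfaction problem (CSP) can be generated when many processors are available. An instance has $n$ variables, each taking at most $q$ values, and $m$ constraints, each involving at most $k$ variables. Every constraint is violated by a uniform assignment with probability at most $p$, and shares variables with at most $D$ other constraints.

For the problem of finding one solution the picture is classical. The Lov\'asz local lemma~\cite{EL} guarantees a solution when $ep(D+1)\le1$, and Moser and Tardos~\cite{MT} showed how to find one by resampling violated constraints. With a little slack in the condition their algorithm runs in polylogarithmic time, both on a parallel machine and on a network. Its output, however, is in general not uniform.

Sampling requires a stronger condition. Unless $\mathrm{NP}=\mathrm{RP}$, there is no polynomial-time approximate sampler once $pD^2$ exceeds a suitable constant, even for monotone CNF formulas of bounded width and degree; see \cite{BGGGS} and \cite[Appendix A]{LWYZZ}. On the algorithmic side a long line of work, including \cite{Moitra,GJL,HSZ,FGYZ,HWY,WY}, approached this barrier. It was recently reached by Liu, Wang, Yin, Zhang and Zhou~\cite{LWYZZ}, who gave an exact sampler with near-linear expected running time when $4ep(D+1)^2\le1$. Approximate samplers at the same scale were obtained by Achlioptas~\cite{Ach} and by Jain, Mizgerd and Pham~\cite{JMP}.

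These three algorithms are sequential, and much less is known in parallel. The partial rejection sampler of Guo, Jerrum and Liu~\cite{GJL} needs few rounds for extremal instances, and for $k$-CNF formulas in which intersecting clauses have large intersections. Liu and Yin~\cite{LY} gave an RNC sampler for $k$-CNF formulas with at most $2^{\gamma k}$ occurrences of each variable, for a constant $\gamma$ well below the critical value $1/2$. For general constraints we know of no earlier sampler of polylogarithmic depth under any condition of the form $pD^C\le c$. Our main result provides one at the optimal scale.

We assume that each constraint is given by the list of its forbidden assignments. We write $N$ for the length of the input and put $\xi\equiv k+D+\log(qN)$.

\begin{thm}\label{t:parallel}
There is a randomized PRAM algorithm which, for every CSP satisfying
\begin{equation}\label{e:cond}
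    40\,p\,(D+1)^2\le1,
\end{equation}
outputs an exactly uniform solution with expected depth $\xi^{O(1)}$ and expected work $N\xi^{O(1)}$. The implied constants are absolute.
\end{thm}

Sampling is therefore in RNC whenever $k$, $D$ and $\log q$ are at most polylogarithmic. If every variable lies in at most $d$ constraints, then \eqref{e:cond} holds for $k$-CNF formulas with $d\le2^{k/2}/(7k)$, and for proper $q$-colourings of $k$-uniform hypergraphs with $d\le q^{(k-1)/2}/(7k)$. Nothing is assumed about the intersections.

The algorithm is also local. In the LOCAL model there is one processor for each constraint, and in every round it may exchange messages with the constraints that share a variable with it.

\begin{thm}\label{t:local}
For every CSP satisfying \eqref{e:cond} and every $\epsilon\in(0,1/2)$, there is a LOCAL algorithm with $O(D^8\log(m/\epsilon))$ rounds whose output is within total variation distance $\epsilon$ of a uniform solution.
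\end{thm}

The dependence on $m$ cannot be improved. Feng, Sun and Yin~\cite{FSY} showed that, for each fixed $q\ge3$, sampling a proper $q$-colouring of a path with $m$ edges to within a small constant in total variation takes $\Omega(\log m)$ rounds. This instance satisfies \eqref{e:cond} when $q\ge360$.

By the usual reduction we can also count in parallel.

\begin{cor}\label{c:count}
Under \eqref{e:cond}, the number of solutions can be estimated within a factor $1\pm\epsilon$, with probability at least $3/4$, in expected depth $(\xi+\log(1/\epsilon))^{O(1)}$ and polynomial expected work.
\end{cor}

We have not tried to optimize the constant $40$ or the power of $D$, and we leave open whether the depth can be made polylogarithmic in $D$ as well. The algorithms of \cite{LWYZZ} need only an oracle that evaluates constraints. When $k$ and $q$ are fixed, such an oracle produces our lists in constant depth.

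\subsection{Proof outline}

The sampler of \cite{LWYZZ} inserts the constraints one at a time. When the new constraint is violated, it deletes nearby constraints, redraws some variables, and inserts the deleted constraints again. These insertions may themselves need repair, so the region affected by one step depends on the current assignment. This is the obstacle to running steps side by side, since a step cannot tell in advance which earlier steps will reach it.

Our approach is to let a step fail. We maintain a set $F$ of enforced constraints and an assignment which is uniform, given $F$, among the solutions of $F$. Invariants of this kind go back to the randomness recycler of Fill and Huber~\cite{FH} and appear in \cite{GJL,FVY}. A failed step removes some constraints from $F$ and leaves them for later. We show that the step can then be arranged so that a region containing everything it reads or writes is drawn \emph{before the assignment is examined}. The interaction between steps is thus dominated by oriented paths in a space-time process which does not depend on the state, and a first moment bound shows that these paths are short. Arguments of this type have been used to bound mixing times \cite{LS,HSZ} and to simulate asynchronous dynamics on a network~\cite{FHY}.

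In Section~\ref{s:prelim} we reduce both theorems to the construction of a single update rule. Section~\ref{s:extremal} gives the rule for extremal instances, where it is very simple, and Section~\ref{s:general} treats general constraints. There we use the expansion of \cite{LWYZZ} over the $2$-trees of Alon~\cite{Alon}, together with their idea of matching its odd and even terms. The new ingredient is a deletion procedure which never inserts a constraint. On success it multiplies the unnormalized law by a known constant, and on failure it still preserves the invariant. Corollary~\ref{c:count} is proved in Section~\ref{s:count}.

\section{Preliminaries}\label{s:prelim}

\subsection{Definition of model}

Let $\pi$ be the uniform measure on the set of all assignments. The set $\C$ of constraints carries a fixed total order, which in the LOCAL model is the order of the identifiers. For $c\in\C$ let $\vbl(c)$ be its set of variables and $A_c$ the event that it is violated. For $T\subseteq\C$ put $\vbl(T)\equiv\bigcup_{c\in T}\vbl(c)$ and $A_T\equiv\bigcap_{c\in T}A_c$. Variables that lie in no constraint are sampled independently and will be ignored.

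Two constraints are adjacent if they share a variable. Distances refer to this graph, and $N_r(T)$ is the set of constraints within distance $r$ of $T$. We may assume that $D\ge1$ and, since $p$ is only an upper bound, that equality holds in \eqref{e:cond}. Set
\[
    \Delta\equiv(D+1)^2,\qquad
    \phi\equiv2p=\frac1{20\Delta}\le\frac1{80},\qquad
    \kappa\equiv1-\phi .
\]
Then $|N_2(c)|\le\Delta$ and $|N_4(c)|\le\Delta^2$ for every $c$.

For $F\subseteq\C$ let $W_F$ be the restriction of $\pi$ to the assignments satisfying all of $F$. Let $Z_F$ be its total mass and $\mu_F\equiv W_F/Z_F$. Our target is $\mu_\C$. We use the local lemma in the following standard form (see the proof of \cite[Lemma 5.1.1]{AS}): if $p\le x(1-x)^D$ for some $x\in(0,1)$, then $Z_F>0$ and $\mu_F(A_c)\le x$ for all $F\subseteq\C$ and $c\notin F$. Taking $x=\phi$ gives
\begin{equation}\label{e:lll}
    \mu_F(A_c)\le\phi\quad(c\notin F),
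    \qquad
    Z_F\ge\kappa Z_{F\setminus\set c}\quad(c\in\C).
\end{equation}

Processors may draw uniform integers from a specified range. In the LOCAL model they know $m$, $D$ and $\epsilon$. On the PRAM we begin by sorting the lists of forbidden assignments and computing the adjacency lists, which is within the bounds of Theorem~\ref{t:parallel}. A constraint can then be evaluated in time $\xi^{O(1)}$.

\subsection{Regular states and update sequence}

A \emph{state} is a pair $(F,X)$, where $F\subseteq\C$ and $X$ is an assignment. Constraints outside $F$ are \emph{pending}. Each variable is owned by the first constraint that contains it. The \emph{data} of a constraint $z$ consist of the bit $\Ind{z\in F}$ and the values of the variables it owns. A random state is \emph{regular} if $X$ has law $\mu_F$ conditionally on $F$.

It is convenient not to normalize. Consider a randomized procedure started with the set $F$, and let $(F',X')$ be its final state. The \emph{yield} of an event $\mathcal E$ is the measure
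\[
    x'\longmapsto\sum_x W_F(x)\,\P\big(\mathcal E,\ X'=x'\mid\text{initial state }(F,x)\big).
\]
We use the same term for the assignment at an intermediate point of the procedure.

An \emph{update rule} gives, for each $c\in\C$, a randomized procedure to be applied when $c$ is pending. Part of its randomness, called the \emph{plan}, is drawn independently of the state. The plan determines an integer \emph{size} $s_c\ge0$ and a \emph{footprint} $R_c\subseteq\C$ containing $c$.

\begin{dfn}\label{d:adm}
An update rule is \emph{admissible} if the following hold for all $c$ and all $F\not\ni c$.
\begin{enumerate}[\quad 1.]
\item \emph{Regularity.} For each $G\subseteq\C$, the yield of $\set{F'=G}$ is a multiple of $W_G$.
\item \emph{Progress.} We always have $F'\subseteq F\cup\set c$. If $X\sim\mu_F$ then $\E|F'|\ge|F|+\frac12$.
\item \emph{Locality.} The footprint has diameter at most $8(s_c+1)$. Drawing the plan and running the procedure take time $(\xi(s_c+1))^{O(1)}$, and involve only the constraints in $R_c$ and their data. Moreover, for every $z\in\C$,
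\begin{equation}\label{e:incoming}
    \sum_{c\in\C}\E\big[\Ind{z\in R_c}\,|R_c|\,2^{s_c+1}\big]\le15\Delta^4 .
\end{equation}
\end{enumerate}
\end{dfn}

Given an admissible rule, put $\eta\equiv1/(30\Delta^4)$ and divide time into slots $j=1,2,\dots$. Select each pair $(j,c)$ independently with probability $\eta$. A selected pair is called an \emph{update}, and it receives its own plan and its own further randomness. Start from $F=\varnothing$ and $X\sim\pi$, and go through the updates in lexicographic order. At $(j,c)$ apply the rule if $c$ is pending, and otherwise do nothing. Let $(F_j,X_j)$ be the state after slot $j$.

\begin{lem}\label{l:term}
For every $j$ we have $\E|\C\setminus F_j|\le me^{-\eta j/2}$. Almost surely $F_j=\C$ for all large $j$, and the final assignment $\sigma$ has law $\mu_\C$.
\end{lem}

\begin{proof}
The initial state is regular. By condition 1, the state is therefore regular before and after the turn of each pair $(j,c)$. By condition 2, the expected increase of $|F|$ during a slot is at least half the expected number of times the rule is applied in it. A pending constraint stays pending until its own turn, so this number is at least $\eta\,\E|\C\setminus F_{j-1}|$ in slot $j$. Hence
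\[
    \E|\C\setminus F_j|\le(1-\eta/2)\,\E|\C\setminus F_{j-1}| .
\]
Once $F_j=\C$ the state no longer changes. By regularity $\P(F_j=\C,\ \sigma=\cdot\,)=\P(F_j=\C)\,\mu_\C$, and we let $j\to\infty$.
\end{proof}

\subsection{Chains of updates}

A \emph{chain} is an increasing sequence of updates in which consecutive footprints intersect. Its \emph{weight} is the sum of $s+1$ over its updates, where $s$ denotes the size. Chains depend only on the selections and the plans, and they include updates at which nothing is done.

\begin{lem}\label{l:chain}
Let $L$ be the largest weight of a chain in a given set of $J$ consecutive slots. Then $\P(L\ge J+\log_2m+r)\le2^{-r}$ for all $r\ge0$.
\end{lem}

\begin{proof}
For $z,z'\in\C$ define
\[
    M(z,z')\equiv\eta\sum_{c}\E\big[\Ind{z,z'\in R_c}\,2^{s_c+1}\big].
\]
By \eqref{e:incoming} the row sums of $M$ are at most $1/2$. For any chain of $\ell$ updates there are constraints $z_0,\dots,z_\ell$ such that the $i$th footprint contains $z_{i-1}$ and $z_i$. The slots of the chain can be chosen in $\binom{J+\ell-1}{\ell}$ ways, and distinct pairs $(j,c)$ are independent. Therefore
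\[
    \E\sum_{\text{chains}}2^{\text{weight}}
    \le\sum_{\ell\ge1}\binom{J+\ell-1}{\ell}\sum_{z_0,\dots,z_\ell}\prod_{i=1}^{\ell}M(z_{i-1},z_i)
    \le m\sum_{\ell\ge0}\binom{J+\ell-1}{\ell}2^{-\ell}=m2^J .
\]
The claim follows from Markov's inequality.
\end{proof}

\begin{ppn}\label{p:reduction}
If there is an admissible update rule, then the conclusions of Theorems~\ref{t:parallel} and~\ref{t:local} hold.
\end{ppn}

\begin{proof}
We begin with the PRAM. Group the slots into epochs of $J=\lceil2\eta^{-1}\log(2m)\rceil$ slots, and stop after the first epoch that ends with $F=\C$. At the start of an epoch draw all its selections and plans in parallel. For each constraint $z$, make an ordered list of the updates whose footprints contain $z$. Then repeatedly execute, simultaneously, every update that is the first unexecuted one in all the lists to which it belongs.

Updates with disjoint footprints commute, so this reproduces the sequential process, and the output is $\sigma$. An update executed in the $i$th repetition is the end of a chain of $i$ updates. With $L$ as in Lemma~\ref{l:chain}, there are thus at most $L$ repetitions, and all sizes are at most $L$. As $J\le\xi^{O(1)}$, the epoch has depth $(\xi(L+1))^{O(1)}$ and work $m(\xi(L+1))^{O(1)}$. By Lemma~\ref{l:chain} their expectations are $\xi^{O(1)}$ and $m\xi^{O(1)}$. By Lemma~\ref{l:term}, epoch $i+1$ is needed with probability at most $2^{-i}$, and this event is independent of the selections and plans of that epoch. Summing over $i$ gives the bounds of Theorem~\ref{t:parallel}.

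For the LOCAL model take
\[
    J=\lceil2\eta^{-1}\log(2m/\epsilon)\rceil,\qquad L_0=J+\lceil\log_2(2m/\epsilon)\rceil .
\]
Each processor holds the randomness of its own updates and the initial values of the variables it owns. Processor $z$ collects everything within distance $8L_0+1$. It simulates, in order, those updates of the first $J$ slots whose footprints lie in $N_{8L_0}(z)$, and outputs the resulting values of its variables.

With probability at least $1-\epsilon$ we have $X_J=\sigma$, and every chain in the first $J$ slots has weight at most $L_0$. Assume this. Let $\mathcal P_z$ be the set of updates in these slots which belong to a chain whose last footprint contains $z$. The bound on diameters shows that all their footprints lie in $N_{8L_0}(z)$, so all of them are simulated. The set $\mathcal P_z$ contains every update that can change the data of $z$. It also contains every update that precedes one of its members and has a footprint meeting the footprint of that member. By induction along the order, each member of $\mathcal P_z$ sees the same data in the simulation as in the true process. Hence the processors jointly output $\sigma$.
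\end{proof}

\section{A simplified proof for extremal instances}\label{s:extremal}

An instance is \emph{extremal} if adjacent constraints are never violated together. Parallel sampling is already known in this case~\cite{GJL}, but it shows how Definition~\ref{d:adm} is used and what is missing in general.

Let the update at $c$ be as follows. If $X$ satisfies $c$, add $c$ to $F$. Otherwise redraw $\vbl(c)$ uniformly and remove $N_1(c)$ from $F$. The first case has yield $W_{F\cup\set c}$. In the second case, the yield before the redraw is
\begin{equation}\label{e:extremal}
    \mathbf 1_{A_c}W_F=\mathbf 1_{A_c}W_{F\setminus N_1(c)},
\end{equation}
since the violation of $c$ forces its neighbours to hold. No constraint of $F\setminus N_1(c)$ involves $\vbl(c)$, so the redraw turns \eqref{e:extremal} into $\pi(A_c)W_{F\setminus N_1(c)}$. This gives regularity. By \eqref{e:lll} the expected increase of $|F|$ is at least $1-\phi-\phi D\ge1/2$. Locality holds with $s_c=0$ and $R_c=N_1(c)$, and Proposition~\ref{p:reduction} applies.

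For a general instance the left side of \eqref{e:extremal} can be smaller than the right side. The missing mass consists of assignments that violate members of $F$, so it has to be created. We will take it from a small portion of the input measure, set aside by coins that do not look at $X$.

\section{General constraints}\label{s:general}

\subsection{Tree of violations}

For each $c\in\C$ we define a finite rooted tree. A node $\alpha$ carries sets of constraints $T_\alpha\subseteq E_\alpha$, and its \emph{frontier} is
\[
    B_\alpha\equiv\set{b\in\C\setminus E_\alpha:\ \operatorname{dist}(b,T_\alpha)=2}.
\]
The root, denoted by $o$, has $T_o=E_o=\set c$. A node $\alpha$ has one child $\alpha b$ for each $b\in B_\alpha$, with
\[
    T_{\alpha b}\equiv T_\alpha\cup\set b,\qquad
    E_{\alpha b}\equiv E_\alpha\cup\set{b'\in B_\alpha:b'\ge b}.
\]
The members of $T_\alpha$ have pairwise disjoint sets of variables, and
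\begin{equation}\label{e:sandwich}
    N_2(T_\alpha)\setminus N_1(T_\alpha)\subseteq E_\alpha\cup B_\alpha\subseteq N_2(T_\alpha).
\end{equation}
We call $\alpha$ odd or even according to the parity of $|T_\alpha|$, and write $S_\alpha\equiv\vbl(N_1(T_\alpha))$. The tree does not depend on the state.

Given $H\subseteq\C$, define the measures
\[
    \nu_\alpha\equiv\Ind{T_\alpha\subseteq H}\,\mathbf 1_{A_{T_\alpha}}W_{H\setminus E_\alpha},
    \qquad
    \bar\nu_\alpha\equiv\Ind{T_\alpha\subseteq H}\,\mathbf 1_{A_{T_\alpha}}W_{H\setminus(E_\alpha\cup B_\alpha)} .
\]
Let $g_\alpha$ be the indicator that $T_\alpha\subseteq H$, that all of $T_\alpha$ is violated, and that all of $(H\cap N_1(T_\alpha))\setminus E_\alpha$ is satisfied. It depends only on the variables in $S_\alpha$. The next lemma is a recursive form of the $2$-tree expansion of \cite{LWYZZ}.

\begin{lem}\label{l:tree}
For every $H$ we have $\nu_o=W_{H\setminus\set c}-W_H$. For every node $\alpha$,
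\begin{equation}\label{e:split}
    \bar\nu_\alpha=\nu_\alpha+\sum_{b\in B_\alpha}\nu_{\alpha b}.
\end{equation}
Here $\nu_\alpha$ is the part of $\bar\nu_\alpha$ on which $H\cap B_\alpha$ is satisfied, and $\nu_{\alpha b}$ is the part on which $b$ is the first violated member of $H\cap B_\alpha$. Moreover
\begin{equation}\label{e:factor}
    \bar\nu_\alpha=g_\alpha\,W_{H\setminus N_2(T_\alpha)},
\end{equation}
and no constraint outside $N_2(T_\alpha)$ involves a variable of $S_\alpha$.
\end{lem}

\begin{proof}
The first identity is immediate, both sides being zero if $c\notin H$. The set $H\setminus E_{\alpha b}$ is the union of $H\setminus(E_\alpha\cup B_\alpha)$ and $\set{b'\in H\cap B_\alpha:b'<b}$, which gives \eqref{e:split} and the description of its terms. By \eqref{e:sandwich}, $H\setminus(E_\alpha\cup B_\alpha)$ is the union of $H\setminus N_2(T_\alpha)$ and $(H\cap N_1(T_\alpha))\setminus E_\alpha$, which gives \eqref{e:factor}. Finally, a constraint sharing a variable with a member of $N_1(T_\alpha)$ lies in $N_2(T_\alpha)$.
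\end{proof}

\subsection{Plans}

A plan rooted at $c$ is generated as follows. Mark each constraint independently with probability $\phi$, drawing a mark only when it is inspected. If $c$ is unmarked, the plan is \emph{trivial}. Otherwise start at the root of the tree of $c$. As long as the frontier of the current node contains a marked constraint, move to the child given by the largest one. Let $\alpha$ be the node at which this walk stops. The plan consists of $\alpha$ together with an independent plan rooted at $b$, with new marks, for every $b\in N_2(T_\alpha)$.

The walk stops at $\alpha$ exactly when the marked members of $E_\alpha\cup B_\alpha$ are those of $T_\alpha$. Writing $t=|T_\alpha|$, this has probability
\begin{equation}\label{e:u}
    u_\alpha\equiv\phi^{t}\kappa^{|E_\alpha\cup B_\alpha|-t}\le\phi^t .
\end{equation}
In particular $c$ and $T_\alpha$ determine $\alpha$, as one sees by marking exactly $T_\alpha$. Define
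\begin{equation}\label{e:a}
    a_\alpha\equiv\frac{p^t\,\kappa^{1-|N_2(T_\alpha)|}}{u_\alpha}.
\end{equation}
By \eqref{e:sandwich} we have $a_\alpha\le(\kappa^{-2\Delta}/2)^t$. Since $\kappa^{2\Delta}\ge1-2\Delta\phi=9/10$, it follows that $a_\alpha\le1$.

The size $s_c$ is the sum of $|T_\alpha|$ over all nodes appearing in the plan, at all depths of the recursion. Let $K_c$ be the union of $\set c$ and these sets $T_\alpha$. The footprint is $R_c\equiv N_4(K_c)$.

\begin{lem}\label{l:plan}
Plans are almost surely finite. For all $s\ge1$ and $c,y\in\C$,
\[
    \P(s_c=s)\le\phi\,(2/5)^{s-1},
    \qquad
    \sum_{c'\in\C}\P(s_{c'}=s,\ y\in K_{c'})\le s\,\phi\,(2/5)^{s-1}.
\]
\end{lem}

The second bound is the one that matters for the threshold. Multiplying the first by the number of roots within distance $2s$ of $y$ would lose a factor $\Delta^s$ and require $pD^4$ to be small. The proof is postponed to Section~\ref{s:remaining}.

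\subsection{Insertion and deletion}

We define two procedures together. The procedure $\Ins(c)$ is the update rule, and is called only when $c\notin F$. The procedure $\Del(c)$ may be called for any $c$. Each takes a plan rooted at $c$ and ends by reporting success or failure. At the start of a call set
\[
    H\equiv F\cup\set c\ \text{ for }\Ins(c),\qquad H\equiv F\ \text{ for }\Del(c).
\]
This set stays fixed during the call, while $F$ changes. The \emph{sources} are the even nodes for $\Ins(c)$ and the odd nodes for $\Del(c)$, and the other nodes are \emph{sinks}. To \emph{release} a sink $\gamma$ means to redraw $S_\gamma$ uniformly, set $F=H\setminus N_2(T_\gamma)$, and fail.

\begin{enumerate}[\quad 1.]
\item Suppose that the plan is trivial. Then $\Del(c)$ sets $F=H\setminus\set c$ and succeeds. The procedure $\Ins(c)$ sets $F=H$ and succeeds if $X$ satisfies $c$, and otherwise releases the root.

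\item Suppose instead that the plan has node $\alpha$, and let $t=|T_\alpha|$. If $\alpha$ is a sink, fail. If it is a source, call $\Del(b)$ for each $b\in N_2(T_\alpha)$ in increasing order, using the attached plans. If one of these calls fails, fail at once and keep the state which it left.

\item Now $F=H\setminus N_2(T_\alpha)$. Independently of $X$, draw $Y$, which is either an assignment of $S_\alpha$ or the symbol $\bot$, with
\begin{equation}\label{e:Y}
    \P(Y=y)=a_\alpha\,p^{-t}\,\Ind{y\text{ violates all of }T_\alpha}\,\pi(X_{S_\alpha}=y).
\end{equation}
If $Y=\bot$ or $g_\alpha(Y)=0$, fail. Otherwise overwrite $X$ on $S_\alpha$ by $Y$.

\item If $X$ violates a member of $H\cap B_\alpha$, let $b$ be the first one and release $\alpha b$. If it violates none and $\alpha\ne o$, release the parent of $\alpha$. In the remaining case $\alpha=o$, so the call is a deletion. Set $F=H\setminus\set c$ and succeed.
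\end{enumerate}

To draw $Y$, keep each $b\in T_\alpha$ independently with probability $\pi(A_b)/p\le1$, and toss one further coin with probability $a_\alpha$. If all these trials succeed, give each $b\in T_\alpha$ a uniform entry of its list and draw the rest of $S_\alpha$ uniformly. Otherwise put $Y=\bot$. This gives \eqref{e:Y} because the members of $T_\alpha$ share no variables.

\begin{dfn}\label{d:exact}
A procedure for deleting $c$ is \emph{exact} if the following hold for every initial set $F$. On success $F'=F\setminus\set c$, and the yield of success is $\kappa W_{F\setminus\set c}$. For each $G\subseteq\C$, the yield of failure with $F'=G$ is a multiple of $W_G$.
\end{dfn}

The point of the definition is that the factor $\kappa$ depends on neither $F$ nor $c$, so it can be compensated in advance through \eqref{e:a}.

\begin{lem}\label{l:onestep}
Suppose that the calls in step 2 are replaced by arbitrary exact procedures, run with fresh randomness. Then $\Del(c)$ is exact, and $\Ins(c)$ satisfies the regularity condition of Definition~\ref{d:adm}.
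\end{lem}

\begin{proof}
Say that an outcome with final set $G$ is \emph{harmless} if its yield is a multiple of $W_G$.

If the node of the plan is a sink, the state is unchanged, and this outcome is harmless because the plan is independent of $X$. Fix a source $\alpha$. After some number of successful calls in step 2, the yield is a multiple of $W_G$ for the current set $G$. By exactness, a failure of the next call is therefore harmless. If all the calls succeed, the yield is
\[
    u_\alpha\,\kappa^{|N_2(T_\alpha)|}\,W_{H\setminus N_2(T_\alpha)} .
\]
A failure in step 3 is decided by $Y$ and $H$ alone and leaves $X$ unchanged, so it is also harmless. Under $W_{H\setminus N_2(T_\alpha)}$ the variables of $S_\alpha$ are uniform and independent of the others. By \eqref{e:Y}, \eqref{e:a} and \eqref{e:factor}, the yield on entering step 4 is therefore
\[
    u_\alpha\,\kappa^{|N_2(T_\alpha)|}\,a_\alpha\,p^{-t}\,g_\alpha\,W_{H\setminus N_2(T_\alpha)}=\kappa\,\bar\nu_\alpha .
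\]
By Lemma~\ref{l:tree}, step 4 passes $\kappa\nu_{\alpha b}$ to each child $\alpha b$. It passes the remainder $\kappa\nu_\alpha$ to the parent of $\alpha$, or to success if $\alpha=o$.

Now fix a sink $\gamma$ and add up the ways in which it is released. Every child $\gamma b$ is a source and contributes $\kappa\nu_{\gamma b}$. If $\gamma\ne o$, its parent is a source and contributes $\kappa\nu_\gamma$. If $\gamma=o$, the call is an insertion, and step 1 contributes $\kappa\mathbf 1_{A_c}W_{H\setminus\set c}=\kappa\nu_o$, since the plan is trivial with probability $\kappa$. In both cases \eqref{e:split} shows that the total yield just before the release is $\kappa\bar\nu_\gamma$. By \eqref{e:factor}, redrawing $S_\gamma$ turns it into
\[
    \kappa\,\E_\pi[g_\gamma]\,W_{H\setminus N_2(T_\gamma)} .
\]
The release of $\gamma$ is thus harmless, and this accounts for all failures.

An insertion succeeds only in step 1, with yield $\kappa W_H$. A deletion succeeds in step 1 with yield $\kappa W_H$, and in step 4 with yield $\kappa\nu_o$. By Lemma~\ref{l:tree} these add up to $\kappa W_{H\setminus\set c}$.
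\end{proof}

\begin{lem}\label{l:exact}
For every $c$, the procedure $\Del(c)$ is exact.
\end{lem}

The recursion need not decrease $|F|$, so this does not follow from Lemma~\ref{l:onestep} by a direct induction. We prove it in Section~\ref{s:remaining}, and first deduce the main results.

\begin{proof}[Proof of Theorems~\ref{t:parallel} and~\ref{t:local}]
By Proposition~\ref{p:reduction} it is enough to show that $\Ins$ is admissible. Regularity follows from Lemmas~\ref{l:onestep} and~\ref{l:exact}.

We next check progress. The inclusion $F'\subseteq F\cup\set c$ is clear from the description. Let $X\sim\mu_F$. By \eqref{e:lll} the insertion succeeds with probability at least $\kappa^2\ge0.97$. The root is released in step 1 with probability at most $\phi$, and this removes at most $\Delta$ constraints.

Suppose that the plan is not trivial. A successful call of $\Del(b)$ has the net effect of removing $b$ alone, and $b\in N_2(K_c)$. At most one release takes place, because it makes all the enclosing calls fail. If $\gamma$ is released then $T_\gamma$ has at most one member outside $K_c$. Hence at most $\Delta(s_c+1)$ constraints are removed. By Lemma~\ref{l:plan} and $\phi\Delta=1/20$,
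\[
    \E|F'|-|F|\ge0.97-\frac1{20}-\frac1{20}\sum_{s\ge1}(s+1)(2/5)^{s-1}
    =0.92-\frac29\ge\frac12 .
\]

It remains to check locality. A call with node $\alpha$ can only release a node $\gamma$ with $T_\gamma\subseteq N_2(T_\alpha)$. Hence the update reads or changes membership in $F$ only within $N_4(K_c)$. It reads or changes only variables of $\vbl(N_3(K_c))$, and their owners lie in $N_4(K_c)$. The set $H$ need not be stored in full, since it agrees with $F$ outside the footprint.

The set $K_c$ has at most $\max(s_c,1)$ members and is connected by steps of length at most two. So $R_c$ has diameter at most $2s_c+8$, and $|R_c|\le\Delta^2\max(s_c,1)$. The plan contains at most $1+\Delta s_c$ calls. All the probabilities used are rationals with $(\xi(s_c+1))^{O(1)}$ bits, so the bound on the running time holds.

Finally, $z\in R_c$ if and only if $K_c$ contains one of the at most $\Delta^2$ members of $N_4(z)$. Trivial plans contribute at most $2\Delta^4$ to the left side of \eqref{e:incoming}. By Lemma~\ref{l:plan} the other plans contribute at most
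\[
    \Delta^2\sum_{s\ge1}s\phi(2/5)^{s-1}\cdot s\Delta^2\cdot2^{s+1}
    =4\phi\Delta^4\sum_{s\ge1}s^2(4/5)^{s-1}
    =900\,\phi\,\Delta^4\le12\Delta^4 .
\]
This proves \eqref{e:incoming}.
\end{proof}

\subsection{Remaining lemmas}\label{s:remaining}

\begin{proof}[Proof of Lemma~\ref{l:plan}]
A \emph{skeleton} is a finite initial part of a non-trivial plan. It specifies the top node and, recursively, the nodes of some of the non-trivial plans attached to nodes already specified. Its size is the sum of $|T_\alpha|$ over these nodes. By \eqref{e:u} and independence, a given skeleton of size $s$ appears in the plan at its root with probability at most $\phi^s$.

We encode a skeleton of size $s$ by a rooted plane tree with $s$ vertices, with vertices labelled by constraints and edges coloured black or white. Each node $\alpha$ of the skeleton contributes one vertex for each member of $T_\alpha$. Every member other than the first is joined by a black edge to an earlier member at distance two. If $\alpha$ is the node of the plan rooted at $b$ and attached to a node $\beta$, then the first vertex of $\alpha$, whose label is $b$, is joined by a white edge to a vertex of $\beta$ whose label is within distance two of $b$. All choices are made by a fixed rule.

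The encoding is injective. The black components give the sets $T_\alpha$ and their first members, which determine the nodes, and the white edges show how the plans are attached. There are at most $4^{s-1}$ plane trees and $2^{s-1}$ colourings. Adjacent vertices have labels within distance two, so once the label of any one vertex is known there are at most $\Delta^{s-1}$ labellings. Thus there are at most $(8\Delta)^{s-1}$ skeletons of size $s$ with root $c$. There are at most $s(8\Delta)^{s-1}$ skeletons of size $s$, with any root, in which the label $y$ occurs.

Since $8\Delta\phi=2/5$, both inequalities follow by a union bound. An infinite plan contains skeletons of arbitrarily large size. Its probability is therefore at most $\sum_{s\ge s_0}\phi(2/5)^{s-1}$ for every $s_0$, and hence is zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:exact}]
We compare with an ideal procedure $\Del_0(c)$, which is used only in this proof. With probability $\kappa Z_{F\setminus\set c}/Z_F$, it removes $c$ from $F$, replaces $X$ by an independent sample from $\mu_{F\setminus\set c}$, and succeeds. Otherwise it fails and changes nothing. This probability is at most one by \eqref{e:lll}, and the procedure is exact.

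For $h\ge1$ let $\Del_h(c)$ be $\Del(c)$ with the calls in step 2 replaced by calls of $\Del_{h-1}$. By Lemma~\ref{l:onestep} and induction, $\Del_h(c)$ is exact for every $h$. If we use the same randomness, $\Del_h(c)$ and $\Del(c)$ agree unless the plan contains a call at depth $h$. By Lemma~\ref{l:plan} the probability of this tends to zero as $h\to\infty$. All the yields in Definition~\ref{d:exact} therefore converge, and the conditions on them are preserved in the limit.
\end{proof}

\section{From sampling to counting}\label{s:count}

\begin{proof}[Proof of Corollary~\ref{c:count}]
Let $c_1,\dots,c_m$ be the constraints and put $\C_i\equiv\set{c_1,\dots,c_i}$. The number of solutions equals the number of assignments times $\prod_{i=1}^mz_i$, where
\[
    z_i\equiv Z_{\C_i}/Z_{\C_{i-1}}=1-\mu_{\C_{i-1}}(A_{c_i})\ge1/2 .
\]
Assume that $\epsilon<1$ and let $r=\lceil8m/\epsilon^2\rceil$. Form the disjoint union of $r$ copies of each of the instances $\C_0,\dots,\C_{m-1}$. It satisfies \eqref{e:cond} with the same parameters, and its length is polynomial in $N/\epsilon$. One application of Theorem~\ref{t:parallel} thus gives $r$ independent samples from every $\mu_{\C_{i-1}}$, within the stated depth and work.

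Let $\hat z_i$ be the fraction of the samples from $\mu_{\C_{i-1}}$ that satisfy $c_i$. The variables $\hat z_i/z_i$ are independent, with mean one and variance at most $1/r$. Their product has mean one and variance at most
\[
    (1+1/r)^m-1\le e^{\epsilon^2/8}-1\le\epsilon^2/4 .
\]
By Chebyshev's inequality it lies within $\epsilon$ of one with probability at least $3/4$. We output the number of assignments times $\prod_i\hat z_i$, which can be computed in polylogarithmic depth.
\end{proof}

\end{document}
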